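\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
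\DeclareMathOperator{\tilt}{tilt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{A Harnack Inequality for Necks and the\\ Regularity of Stationary Varifolds and\\ Tangent Flows at Crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a stationary integral $n$-varifold in a smooth Riemannian $(n+1)$-manifold. Suppose that one tangent cone of $V$ at a point $p$ is the sum of two distinct hyperplanes, and that either $V$ is a cycle mod $2$ or the angle between the hyperplanes is not $\pi/3$. We prove that near $p$ the varifold is the sum of two smooth minimal hypersurfaces. In particular, the tangent cone is unique, and Scherk necks cannot accumulate at $p$. No stability, minimizing, graphicality or no-gap hypothesis is made. More precisely, we prove that such a varifold, if weakly close to a pair of hyperplanes, either consists of two smooth sheets or has no point of density $2$ at all. As an application, consider a tangent flow of density less than $3$ of a cyclic mod $2$ Brakke flow of hypersurfaces. We show that it is a smooth immersed shrinker, except at points with a double plane as tangent cone and on a set of dimension at most $n-3$. This bound is sharp. The main tool is a Harnack inequality for the size of necks.
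\end{abstract}

{\small\tableofcontents}

\section{Introduction and main results}

This paper concerns the top stratum of the singular set for static and selfsimilar solutions of the mean curvature flow. Both are described by $n$-dimensional integral varifolds $V$ which are stationary,
\begin{equation}
\int \dv_V W\, d\|V\|=0\qquad\text{for all } W\in C^1_c ,
\end{equation}
for a suitable Riemannian metric. The metric is Euclidean for static Brakke flows in $\R^{n+1}$, and is $e^{-|p|^2/2n}$ times the Euclidean metric for shrinkers.

The stratification of White \cite{White_strat} and its quantitative refinement by Cheeger, Haslhofer and Naber \cite{CHN} bound the size of the singular strata of a Brakke flow. To pass from such bounds to a regularity theorem one has to understand the solution near the most symmetric singular models. Apart from planes with multiplicity, these are static unions of half-planes with a common boundary. The case of three half-planes was settled for stationary varifolds by Simon \cite{Simon}. However, triple junctions do not occur in the flows that one constructs from smooth closed hypersurfaces \cite{White_chains}. For those flows the first case is that of four half-planes, which by stationarity form two crossing hyperplanes.

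Crossings behave very differently from triple junctions. The singly periodic Scherk surfaces are smooth, embedded and minimal, and after scaling down they are arbitrarily close to two crossing planes. So closeness to a crossing does not force any singularity. A priori, a stationary varifold could cross itself along part of the axis and be desingularized by necks along another part, or necks could shrink and accumulate at a single singular point.

Our first main result, Theorem \ref{t:cone}, says that this does not happen: a point at which one tangent cone is a crossing is a transverse intersection point of two smooth minimal hypersurfaces. Our second main result, Theorem \ref{t:dichotomy}, is the underlying $\eps$-regularity theorem. It says that a crossing is resolved either everywhere or nowhere. Our third result, Corollary \ref{c:three}, is a sharp partial regularity theorem below density $3$, up to double planes. It applies in particular to tangent flows.

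The proof rests on the fact that necks carry a stress of definite sign. Write $\R^{n+1}=\R^2_x\times\R^{n-1}_y$, where $\{x=0\}$ is the axis, and let $\nu_y$ be the component of the normal of $V$ along the axis. We show that the necks are measured by the matrix valued measure $T=\nu_y\otimes\nu_y\,\|V\|$, which is concentrated near the axis. To leading order, stationarity gives
\begin{equation}\label{e:heur}
\dv_y\big((\operatorname{tr}T)\,\mathrm{Id}+T\big)=0 .
\end{equation}
The tensor in (\ref{e:heur}) is uniformly positive definite relative to its trace. As a consequence, $r^{-n}\operatorname{tr}T(B_r)$ cannot decrease as $r\to 0$. On the other hand, necks save area, so at a point of density $2$ the same quantity has to decay. Hence there are no necks.

The difficulty is that the necks can be smaller than any power of the scale, and thus far smaller than the bending of the sheets. We therefore compare $V$ with pairs of exact minimal hypersurfaces, and we prove (\ref{e:heur}) with an error that is superlinear in the excess over such a pair. This is what allows us to conclude that the excess vanishes, and not only that it decays quickly.

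\begin{remark}
The results of this paper cover static and selfsimilar flows. We do not prove the analogous statement for arbitrary time-dependent Brakke flows, and we do not treat planes of multiplicity two.
\end{remark}

\subsection{Basic notions and the regularity theory of Allard and Simon}

Throughout, $n\geq2$. We write $\Theta(V,p)$ for the density of $V$ at $p$, and $|\Sigma|$ for the multiplicity one varifold of a hypersurface $\Sigma$. We call $V$ a \emph{cycle mod $2$} if its associated flat chain mod $2$ has no boundary, see \cite{White_chains}. Examples are boundaries of sets, and limits of smooth properly immersed minimal hypersurfaces.

\begin{definition}
A \emph{crossing} is a cone $\bC=|P_1|+|P_2|$, where $P_1\neq P_2$ are hyperplanes through the origin. Its \emph{axis} is $P_1\cap P_2$, and its \emph{angle} is the angle in $(0,\pi/2]$ between $P_1$ and $P_2$. A varifold $V$ is \emph{admissible} for $\bC$ if $V$ is a cycle mod $2$ or if the angle of $\bC$ is different from $\pi/3$.
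\end{definition}

The angle $\pi/3$ is special because such a crossing can split into two triple junctions.

To measure weak closeness of Radon measures in a ball $B$ of radius $r$ we use
\begin{equation}
\bF_B(\mu,\mu')=r^{-n-1}\sup\Big\{\int\psi\,d(\mu-\mu'):\ \Lip\psi\leq1,\ \spt\psi\subset B\Big\},
\end{equation}
and in this expression we identify varifolds and planes with their weight measures.

By Allard's theorem \cite{Allard}, a stationary integral varifold close to a plane of multiplicity one is a smooth graph. Simon \cite{Simon} developed a theory for cylindrical tangent cones which requires that points of large density occur near every point of the axis. This no-gap property is automatic for triple junctions. Scherk's surfaces show that it fails near crossings.

\subsection{Regularity results near a crossing}

\begin{theorem}\label{t:cone}
Let $V$ be a stationary integral $n$-varifold in a smooth Riemannian $(n+1)$-manifold. Suppose that some tangent cone of $V$ at $p$ is a crossing, for which $V$ is admissible. Then in a neighborhood of $p$,
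\[
V=|\Sigma_1|+|\Sigma_2| ,
\]
where $\Sigma_1,\Sigma_2$ are smooth embedded minimal hypersurfaces that meet transversally.
\end{theorem}

This follows from an effective statement, in which $g_0$ denotes the Euclidean metric.

\begin{theorem}[$\eps$-regularity]\label{t:dichotomy}
For every crossing $\bC$ in $\R^{n+1}$ there is an $\eps>0$ with the following property. Let $g$ be a smooth metric on $B_2$, and let $V$ be an admissible $g$-stationary integral varifold in $B_2$ with
\[
\|g-g_0\|_{C^{11}}+\bF_{B_2}(V,\bC)\leq\eps .
\]
Then one of the following holds.
\begin{enumerate}
\item In $B_1$, $V$ is the sum of two smooth minimal graphs over $P_1$ and $P_2$.
\item $\Theta(V,p)<2$ for every $p\in B_1$.
\end{enumerate}
\end{theorem}

\begin{remark}
Thus a single point of density $2$ replaces the no-gap hypothesis. The second alternative occurs for Scherk's surfaces. For $n=3$ it also occurs for the cones over the Lawson surfaces $\xi_{k,1}$ with $k$ large \cite{Lawson}, which are singular at the origin.
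\end{remark}

Let $\cS(V)$ be the set of points of $\spt V$ near which $V$ is neither one smooth embedded hypersurface nor the sum of two transverse ones, each with multiplicity one. Let $\cF(V)$ be the set of points at which some tangent cone is a hyperplane of multiplicity two.

\begin{corollary}\label{c:three}
Let $V$ be a stationary integral $n$-varifold in a smooth Riemannian $(n+1)$-manifold. Suppose that $V$ is a cycle mod $2$ and that $\Theta(V,\cdot)<3$. Then
\[
\dim\big(\cS(V)\setminus\cF(V)\big)\leq n-3 ,
\]
and $\cS(V)\subset\cF(V)$ if $n=2$.
\end{corollary}

\begin{remark}
The bound is attained by the product of $\R^{n-3}$ with the cone over the Clifford torus. In the second alternative of Theorem \ref{t:dichotomy} the set $\cF(V)$ does not meet $B_1$. Hence \emph{every} stationary cycle mod $2$ close to a crossing is smoothly immersed in $B_1$ outside a closed set of dimension at most $n-3$, and is smoothly immersed everywhere in $B_1$ if $n=2$.
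\end{remark}

\begin{corollary}\label{c:flow}
Let $\cM$ be an integral Brakke flow of hypersurfaces in $\R^{n+1}$ that is cyclic mod $2$, and let $X$ be a point of Gaussian density less than $3$. Let $N$ be the time $-1$ slice of a tangent flow at $X$. Then $\dim(\cS(N)\setminus\cF(N))\leq n-3$. In particular, if $\cF(N)=\emptyset$, then outside a closed set of dimension at most $n-3$, which is empty for $n=2$, $N$ is a smooth immersed shrinker whose self-intersections are transverse and double.
\end{corollary}

\subsection{Relationship with other works on the singular set}

The strata of a stationary varifold are rectifiable by Naber and Valtorta \cite{NV}. Two recent preprints \cite{OA1,OA2} prove that the whole singular set of a stationary integral $n$-varifold has dimension at most $n-1$. These results do not describe the varifold near a point of the top stratum, and we do not use them.

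Simon's theorem on triple junctions was extended to polyhedral cones by Colombo, Edelen and Spolaor \cite{CES}, and to Brakke flows by Tonegawa and Wickramasekera \cite{TW} and by Stuvard and Tonegawa \cite{ST}. Junctions of four or more sheets have been analyzed for stable varifolds \cite{Wick,MW}, for two-valued graphs \cite{Becker}, and for minimizers mod $p$ \cite{DHMSS}. See also \cite{BMW,KMW} for branch points under structural hypotheses. In these settings the hypotheses exclude Scherk necks from the outset. To our knowledge, for general stationary integral varifolds the conclusion of Theorem \ref{t:cone} is new even for surfaces in $\R^3$.

Theorem \ref{t:cone} should be contrasted with the example of De Lellis, Hirsch, Lihn and Spolaor \cite{DHLS}. They construct a stationary varifold in a smooth metric whose topology accumulates at a point with a double plane as tangent cone. By Theorem \ref{t:cone}, no smooth metric allows this at a crossing for which the varifold is admissible.

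For mean curvature flow, sharp estimates for the singular set are known in the mean convex case \cite{CHN,FangLi} and for embedded surfaces in $\R^3$ \cite{BK,HJ}. Ilmanen \cite{Ilmanen} proved that the tangent flows of smooth embedded surfaces in $\R^3$ have smooth support. In higher dimensions he conjectured the bound $n-3$ for their singular set. Corollary \ref{c:flow} gives this bound below density $3$, up to smooth crossings and double planes.

Several ingredients of our proof have well known antecedents. The identity that relates area to the tilt along the axis goes back to Simon \cite{Simon}. The use of a conservation law for a concentrated stress is familiar from Lin's work on harmonic maps \cite{Lin}, and the balancing of Scherk necks from the gluing constructions of Kapouleas \cite{Kap}. Our Lipschitz approximation follows the pattern of Brakke \cite{Brakke}. Correcting an averaged graph to an exact solution is a form of Almgren's center manifold idea, used for stationary varifolds in \cite{BDF,OA2}. The new point is that, relative to such exact solutions, the necks themselves satisfy a Harnack inequality.

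\section{Preliminaries}

We fix a crossing $\bC$ with axis $\{0\}\times\R^{n-1}$ and write $p=(x,y)\in\R^2\times\R^{n-1}$. Let $n_i$ be a unit normal of $P_i$, let $\pi_i$ be the orthogonal projection to $P_i$, and let $D_r$ denote the disc of radius $r$ in either plane. Constants $c,C$ depend only on $n$ and $\bC$, unless a subscript indicates otherwise.

\subsection{Stationary varifolds}

We regard $V$ as a rectifiable set with integer multiplicity. Its \emph{Euclidean} weight is denoted by $\mu$ and its Euclidean unit normal, defined up to sign, by $\nu=(\nu_x,\nu_y)$. We write $\int h\,dV=\int h(p,\nu(p))\,d\mu(p)$. Stationarity for $g$ means that $\int I_W\,dV=0$ for all compactly supported $W$, where
\begin{equation}\label{e:I}
I_W(p,\nu)=\dv W-\langle\nu,DW\,\nu\rangle+A(p,\nu)\cdot DW+B(p,\nu)\cdot W
\end{equation}
and $\|A\|_{C^2}+\|B\|_{C^2}\leq C\|g-g_0\|_{C^3}$.

We use the following standard facts. They hold uniformly for metrics close to $g_0$, as one sees by embedding isometrically.
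\begin{itemize}
\item The monotonicity formula, the constancy theorem, and Allard's compactness and regularity theorems \cite{Allard}.
\item A stationary integral $1$-varifold is locally a finite union of geodesic segments, and at each vertex the outgoing unit vectors, counted with multiplicity, sum to zero \cite{AA}.
\item A limit of stationary integral varifolds that are cycles mod $2$ is a cycle mod $2$ \cite{White_chains}.
\end{itemize}
Put $[g]=\|Dg\|_{C^{10}(B_8)}$. If $g(0)=g_0$, monotonicity gives
\begin{equation}\label{e:mono}
\mu(B_r)\geq(1-C[g])\,\Theta(V,0)\,\omega_nr^n\qquad(r\leq1).
\end{equation}

\subsection{Reference pairs and the excess}\label{ss:ref}

A \emph{reference pair} $f=(f_1,f_2)$ consists of functions $f_i$ on $D_4\subset P_i$, with graphs $R_i$. We put
\[
\|f\|=\sum_i\|f_i\|_{C^{6,1/2}(D_4)},\qquad K(f)=\sum_i\|D^2f_i\|_{C^{4,1/2}(D_{1/2})} .
\]
Let $n_1^*,n_2^*\in\R^2$ be the basis dual to $n_1,n_2$. For small $\|f\|$, the map
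\[
\Psi_f(p)=p-f_1(\pi_1p)\,n_1^*-f_2(\pi_2p)\,n_2^*
\]
is a diffeomorphism close to the identity. It preserves $y$ and takes $R_i$ into $P_i$. We call it the \emph{adapted chart} of $f$. In the adapted chart we define the cylinders $Z_\rho=\{|x|<\rho,\ |y|<\rho\}$, the function $\tilt(\nu)=\min_i|\nu\wedge n_i|$, and the measures
\begin{equation}
\fm=\tilt^2\mu,\qquad \ft=|\nu_y|^2\mu,\qquad \fh=\dist(\cdot,P_1\cup P_2)^2\mu .
\end{equation}
Note that $\ft\leq\fm$. A subscript $f$ will indicate the chart when necessary.

\begin{definition}
Let $0<e\leq\eps$ and $3/4\leq\rho\leq1$. An \emph{$(\eps,\rho,e)$-configuration} $(V,g,f)$ consists of a smooth metric $g$ on $B_8$ with $g(0)=g_0$, an admissible $g$-stationary integral varifold $V$ in $B_8$, and a reference pair $f$, such that
\begin{enumerate}
\item $\mu(B_r(q))\leq4\omega_nr^n$ for all balls $B_r(q)\subset B_8$,
\item $[g]+\|f\|+\bF_{B_1}(\mu,\bC)\leq\eps$,
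\item $R_1$ and $R_2$ are $g$-minimal in $\Psi_f^{-1}(Z_\rho)$,
\item $\fm(Z_\rho)+\fh(Z_\rho)\leq e$.
\end{enumerate}
\end{definition}

In the adapted chart the metric is $C\eps$-close to $g_0$ in $C^5$, and both planes are minimal in $Z_\rho$. To a configuration we attach four lengths,
\begin{equation}\label{e:scales}
r_0=e^{\frac1{2n+4}}\ \ll\ \ell=e^{2a}\ \ll\ s=e^{b}\ \ll\ \tau=e^{\alpha}.
\end{equation}
The exponents $1\gg a\gg b\gg\alpha>0$ depend only on $n$ and are chosen in this order. Below, $N$ denotes a dimensional exponent that does not depend on this choice. Since $\mu(B_r(q))\geq cr^n$ for $q\in\spt\mu$, we have the height bound
\begin{equation}\label{e:height}
\dist(p,P_1\cup P_2)\leq Cr_0^2\qquad\text{for }p\in\spt\mu\cap Z_{\rho-r_0}.
\end{equation}

\subsection{Two rigidity lemmas}

Split $\mu=\mu_1+\mu_2$, where $\mu_i$ is the part on which the minimum defining $\tilt$ is attained by $n_i$. Ties are assigned to $\mu_1$.

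\begin{lemma}\label{l:two}
Let $V$ be a stationary integral varifold in a Euclidean ball with $\tilt=0$ almost everywhere. Then $\mu_i$ is a locally finite sum of translates of $P_i$ with integer multiplicities.
\end{lemma}

\begin{proof}
Let $v_i\in P_i$ be a unit vector orthogonal to the axis. The vector $n_2$ is orthogonal to $P_2$, and its projection to $P_1$ is a nonzero multiple of $v_1$. Testing stationarity with $\psi n_2$ therefore gives $\partial_{v_1}\mu_1=0$. Likewise $\partial_{v_2}\mu_2=0$. Testing with fields parallel to the axis shows that $\mu$ is invariant along the axis. Then so are its tangent planes, and hence so are $\mu_1$ and $\mu_2$. Thus $\mu_i$ is invariant along $P_i$, and integrality gives the claim.
\end{proof}

The next lemma is the only place where admissibility is used.

\begin{lemma}\label{l:network}
There is a $\beta_0>0$ with the following property. Let $V$ be an admissible stationary integral varifold in the Euclidean ball $B_1$, with $\nu_y=0$ almost everywhere. Suppose that $\bF_{B_1}(\mu,L_1+L_2)\leq2\beta_0$ for some translates $L_i$ of $P_i$. Then $V$ is a sum of hyperplanes in $B_{3/4}$.
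\end{lemma}

\begin{proof}
As above, $V$ is invariant along the axis. So it is the product of $\R^{n-1}$ with a stationary integral $1$-varifold $\Gamma$ in the unit disc. Consider a sequence with $\beta_0\to0$. Then $\Gamma$ converges to at most two lines, one parallel to each $v_i$. By Allard's theorem, away from the intersection point of these lines $\Gamma$ consists of segments of multiplicity one. It remains to study a small disc $D$ about the intersection point. The network enters $D$ through four segments, whose directions are close to $\pm v_1,\pm v_2$.

By monotonicity, every vertex in $D$ has at most four edges, counted with multiplicity. Four unit vectors in the plane with sum zero form two opposite pairs, so at such a vertex we can continue the edges straight through. If $V$ is a cycle mod $2$, there are no vertices with three edges, and we are done.

Otherwise, this continuation decomposes $\Gamma\cap D$ into connected immersed stationary networks whose only vertices are triple junctions. Each lies in the convex hull of its ends on $\partial D$. So one that contains a triple junction has at least three ends, and thus has an end close to $\pm v_1$ and an end close to $\pm v_2$. But the directions of all its edges differ by multiples of $\pi/3$. In the limit, the angle of $\bC$ would be $\pi/3$. Hence there are no triple junctions.
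\end{proof}

\section{Approximation by graphs}

In this section we approximate $V$ by two Lipschitz graphs, with an error that is controlled by the tilt \emph{along the axis}. We then use these graphs to correct the reference pair. Throughout, $(V,g,f)$ is an $(\eps,\rho,e)$-configuration with $\eps$ sufficiently small. Until Section \ref{ss:correct} we work in the adapted chart.

\subsection{Flat balls}

Fix a small $\beta\leq\beta_0$, depending only on $n$ and $\bC$. We call a ball $B$ \emph{flat} if there are translates $L_i$ of $P_i$ with $\bF_B(\mu_i,L_i)\leq\beta$ for $i=1,2$. We call $L_i$ the $i$-th plane of $B$; it is allowed to miss $B$. Testing with the distance to one of the planes, truncated by the distance to the boundary, gives the following.
\begin{equation}\label{e:compare}
\parbox{0.85\textwidth}{If two flat balls of radius at most $4r$ contain $B_r(q)$, and the $i$-th plane of one of them meets $B_{r/2}(q)$, then their $i$-th planes have distance at most $C\beta r$.}
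\end{equation}

\begin{lemma}\label{l:flat}
There is a $\lambda>0$ such that:
\begin{enumerate}
\item If $B_r(q)\subset Z_\rho$ is flat and $\fm(B_r(q))\leq\lambda r^n$, then $B_{r'}(q')$ is flat whenever $|q'-q|\leq r/8$ and $r/4\leq r'\leq r/2$.
\item For $q\in Z_{\rho-10r_0}$, the ball $B_{r_0}(q)$ is flat, with planes $P_1$ and $P_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, rescale to $B_1$ and let $\lambda,\eps\to0$. By Lemma \ref{l:two}, $\mu_i$ converges to a sum of translates of $P_i$, at distance at most $\beta$ from a single translate. Every translate in this sum that meets $B_{3/4}$ lies within $C\beta$ of that single one. Comparing masses, there is at most one of them, and it has multiplicity one. So the smaller balls are eventually flat, a contradiction.

For (2), note that $r_0^{-n}\fm(Z_\rho)\leq r_0^{n+4}$. By compactness, Lemma \ref{l:two} and (\ref{e:height}), in each ball $B_{4r_0}(q)$ with $q\in Z_{\rho-5r_0}$ the measure $\mu_i$ is as close as we like to $k_iP_i$, for an integer $k_i\geq0$. For $q\in P_i$ this integer is unique, and it is the same for centers at distance at most $r_0$. So it is constant on $P_i\cap Z_{\rho-5r_0}$. Near a point of $P_i$ with $|x|=1/4$ and $y=0$, Allard's theorem shows that $V$ is a graph of multiplicity one and small slope. Hence $k_i=1$.
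\end{proof}

\subsection{Lipschitz approximation}

\begin{proposition}\label{p:lip}
There are functions $u_i:P_i\to\R$ with $|u_i|\leq r_0$ and $\Lip u_i\leq C\beta$ that have the following properties. Let $G=G_1+G_2$ be the sum of their graphs, let $\fb$ be the weight of the total variation of $V-G$, and put
\[
\fa=\fb+\sum_i|\nabla u_i|^2\,\|G_i\| .
\]
Let $\eta>0$, and suppose that $\eps$ is small depending on $\eta$. Then for every Lipschitz function $w\geq0$ supported in $Z_{\rho-100r_0}$,
\begin{equation}\label{e:bad}
\int w\,d\fb\leq C_\eta\int w\,d\ft+\eta\int w\,d\fm+C_\eta\Lip(w)\,r_0e .
\end{equation}
Moreover, $\fm\leq\fa\leq C(\fm+\fb)$, and
\begin{equation}\label{e:L2}
\fa(Z_{\rho-200r_0})\leq Ce,\qquad
\|u\|^2:=\sum_i\int_{P_i\cap Z_{\rho-200r_0}}u_i^2\leq C\big(\fh(Z_\rho)+r_0^2e\big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the graphs.} Put $r_k=2^{-k}r_0$. Call a ball of radius $r\leq r_0$ \emph{bad} if its $\fm$-measure exceeds $\lambda r^n$. Let $C_1$ be a large constant, independent of $\beta$. Let $\cG_i$ be the set of $q\in Z_{\rho-10r_0}$ such that for every $k$ the ball $B_{r_k}(q)$ is flat, with an $i$-th plane passing within $C_1\beta r_k$ of $q$.

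Let $q,q'\in\cG_i$. If $|q-q'|\leq r_0/8$, apply (\ref{e:compare}) at the scale $r_k$ with $r_k/16<|q-q'|\leq r_k/8$. Otherwise use that $\cG_i$ lies within $C\beta r_0$ of $P_i$. In both cases $|\langle q-q',n_i\rangle|\leq C\beta|q-q'|$. So $\cG_i$ lies in the graph of a function $u_i$ with the stated bounds.

At each point of $\cG_i$ the measure $\mu_i$ has positive lower density, and upper density less than $3/2$. Since $V$ is integral, it follows that $V$ restricted to $\cG_i$ is $\cG_i$ with multiplicity one. The set $\cG_1\cap\cG_2$ is $\cH^n$-null. Thus $V=G$ on $\cG_1\cup\cG_2$.

Next, $\mu_i$-almost every $q\in Z_{\rho-10r_0}$ that is not the center of a bad ball lies in $\cG_i$. Indeed, all the balls $B_{r_k}(q)$ are flat by Lemma \ref{l:flat}. For large $k$ their $i$-th planes pass within $C\beta r_k$ of $q$, because $\mu_i$ has an approximate tangent plane at $q$. By (\ref{e:compare}) the distance from $q$ to the $i$-th plane grows by at most $C\beta r_k$ in passing from $r_{k+1}$ to $r_k$. Summing gives the claim.

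Finally, let $z\in P_i\cap Z_{\rho-20r_0}$, and put $q_0=z$. As long as $B_{r_k}(q_k)$ is flat and not bad, let $q_{k+1}$ be the point of its $i$-th plane above $z$. By induction, using Lemma \ref{l:flat} and (\ref{e:compare}), we have $|q_{k+1}-q_k|\leq C\beta r_k$, and $B_{r_{k+1}}(q_{k+1})$ is flat. If the process never stops, the same two facts show that $\lim q_k\in\cG_i$. Hence either $z\in\pi_i(\cG_i)$, or $z$ lies below the center of a bad ball, and this center is within $r_0$ of $z$.

\emph{Step 2: covering.} Fix $\gamma>0$ so small that $\gamma^2\mu(B)\leq\lambda r^n/2$ for all balls $B$ of radius $r$. A bad ball then satisfies $\mu(B\cap\{\tilt>\gamma\})\geq\lambda r^n/2$. We apply Vitali's lemma to the bad balls from Step 1. On a ball of radius $10r_0$ the function $w$ oscillates by at most $20r_0\Lip(w)$, and $\mu(Z_\rho\cap\{\tilt>\gamma\})\leq Ce$. This gives
\begin{equation}\label{e:step2}
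\int w\,d\fb\leq C\int_{\{\tilt>\gamma\}}w\,d\mu+C\Lip(w)\,r_0e .
\end{equation}

\emph{Step 3: large tilt forces tilt along the axis.} Fix $\lambda_1=c\gamma^2\leq\lambda$ with $c$ small. For $\mu$-almost every $q\in\spt w$ with $\tilt>\gamma$, there is a radius $0<r\leq r_0/40$ such that
\[
\fm(B_r(q))\geq\lambda_1r^n,\qquad \fm(B_{r'}(q))<\lambda_1r'^{\,n}\quad\text{for }2r\leq r'\leq r_0 .
\]
By Lemma \ref{l:flat}, $B_{10r}(q)$ is flat. We claim that for every $\eta'>0$ there is a $c'>0$ such that, for small $\eps$,
\begin{equation}\label{e:alt}
\ft(B_{10r}(q))\geq c'r^n\qquad\text{or}\qquad\mu\big(B_{5r}(q)\cap\{\tilt>\gamma\}\big)\leq\eta'r^n .
\end{equation}
If not, rescale $B_{10r}(q)$ to $B_1$ and let $c',\eps\to0$. By Lemma \ref{l:network} the limit is a sum of hyperplanes in $B_{3/4}$. Its $\fm$-measure is at most $\lambda_1$, so those of the hyperplanes that meet $\overline{B}_{1/2}$ have $\tilt^2\leq C\lambda_1<\gamma^2$. Varifold convergence then gives the second alternative, a contradiction.

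For the points satisfying the first alternative, apply Vitali's lemma to the balls $B_{10r}(q)$. For the others, apply it to the balls $B_r(q)$, and use $r^n\leq\fm(B_r(q))/\lambda_1$. We obtain
\[
\int_{\{\tilt>\gamma\}}w\,d\mu\leq\frac{C}{c'}\int w\,d\ft+\frac{C\eta'}{\lambda_1}\int w\,d\fm+C_{\eta'}\Lip(w)\,r_0e .
\]
Together with (\ref{e:step2}) this proves (\ref{e:bad}).

\emph{Step 4: the remaining bounds.} On $G_i$ we have $c|\nabla u_i|\leq\tilt\leq|\nabla u_i|$, which gives $\fm\leq\fa\leq C(\fm+\fb)$. The first bound in (\ref{e:L2}) follows from (\ref{e:bad}) with a cutoff function $w$. On the part of $G_i$ where $|x|\geq Cr_0$ we have $|u_i|=\dist(\cdot,P_1\cup P_2)$. So this part contributes at most $C(\fh(Z_\rho)+r_0^2e)$ to $\|u\|^2$. The remaining strip is handled by the Poincar\'e inequality on segments of length $Cr_0$ orthogonal to the axis.
\end{proof}

\subsection{Taylor expansion}

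Let $h(p,\nu)$ be a $C^2$ function, even in $\nu$ and supported over $Z_{\rho-300r_0}$. Put $|h|_*(p)=\|h(p,\cdot)\|_{C^2}$. Let $\cL(h)$ be the derivative at $t=0$ of the integral of $h$ over the graphs of $tu_1$ and $tu_2$. We define the remainder
\[
\cE(h)=\int h\,dV-\int h\,d\bC-\cL(h),
\]
which is linear in $h$.

\begin{lemma}\label{l:taylor}
We have
\begin{equation}\label{e:taylor}
|\cE(h)|\leq C\int|h|_*\,d\fa+C\|h\|_{C^2}\big(\|u\|^2+\|u\|\,e^{1/2}\big).
\end{equation}
If $W$ is tangent to both $P_1$ and $P_2$, then $\int I_W\,d\bC=\cL(I_W)=\cE(I_W)=0$.
\end{lemma}

\begin{proof}
Replacing $V$ by $G$ costs at most $\int|h|_*\,d\fb$. Write $\int h\,dG_i=\int_{P_i}H(z,u_i,\nabla u_i)\,dz$. Expand $H$ first in $\nabla u_i$, at the fixed height $u_i$, and then expand the two resulting coefficients in $u_i$. The remainders are bounded by $C|h|_*|\nabla u_i|^2$, with $|h|_*$ evaluated on the graph, and by $C\|h\|_{C^2}(u_i^2+|u_i||\nabla u_i|)$. This proves (\ref{e:taylor}).

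For smooth $u_i$, the first variation of the graph of $tu_i$ is the integral of its mean curvature against the normal component of $W$. Both factors are $O(t)$, since $P_i$ is minimal and $W$ is tangent to it. So the terms of order zero and one vanish. By approximation the same holds for Lipschitz $u_i$. Finally, $\int I_W\,dV=0$.
\end{proof}

\subsection{Correcting the reference pair}\label{ss:correct}

\begin{proposition}\label{p:correct}
There is a reference pair $f'$, whose graphs are $g$-minimal in $\Psi_{f'}^{-1}(Z_{\rho-\tau})$, such that
\begin{gather}
\fm_{f'}(Z_{\rho-\tau})\leq Ce,\qquad\fh_{f'}(Z_{\rho-\tau})\leq e^{1+2a},\label{e:new}\\
\|f'-f\|\leq e^{1/4},\qquad\|f'-f\|_{C^{6,1/2}(D_{1/2})}\leq C\big(\fh_f(Z_\rho)^{1/2}+e^{1/2+a}\big).\label{e:change}
\end{gather}
\end{proposition}

\begin{proof}
We return to the original coordinates. There $G_i$ is the graph of $f_i+u_i$ for a new function $u_i$, which satisfies the bounds of Proposition \ref{p:lip} up to constants. For $0<\kappa<1$ let $U_\kappa$ be the projection to $P_i$ of $R_i\cap\Psi_f^{-1}(Z_{\rho-\kappa\tau})$. Let $\mathcal{Q}$ be the Euler--Lagrange operator of the $g$-area of graphs over $P_i$, and let $J$ be its linearization at $f_i$. This is a symmetric operator in divergence form, close to the Laplacian.

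Put $d_j(p)=\langle p,n_j\rangle-f_j(\pi_jp)$ for $j=1,2$. Given $\psi\in C_c^\infty(U_{1/4})$, let
\[
W=(\psi\circ\pi_i)\,\zeta(d_i)\,(D\Psi_f)^{-1}n_i^* ,
\]
where $\zeta$ is a cutoff function of width $c\tau$ that equals $1$ near $0$. Then $W(d_i)=\psi$ on $R_i$, and $W$ is tangent to the other sheet. We expand $\int I_W\,dV=0$ as in Lemma \ref{l:taylor}. The terms of order zero vanish by minimality, and only $R_i$ contributes a linear term. We get
\begin{equation}\label{e:jacobi}
\Big|\int u_i\,J\psi\Big|\leq C\tau^{-N}e\,\|\psi\|_{C^3}.
\end{equation}

Let $\bar u$ be the mollification of $u_i$ at scale $\ell$. Let $\vartheta$ be a cutoff function supported in $U_{1/2}$, equal to $1$ on $U_{3/4}$, with $|D^k\vartheta|\leq C\tau^{-k}$ for $k\leq7$. The coefficients of $J$ are Lipschitz. So moving the mollifier from $u_i$ to a test function $\psi$ in the bilinear form of $J$ costs at most $C\ell\|u_i\|_{H^1}\|\psi\|_{H^1}$. Hence (\ref{e:jacobi}) gives
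\[
\|\vartheta J\bar u\|_{H^{-1}}\leq C\tau^{-N}\big(\ell e^{1/2}+\ell^{-N}e\big)\leq Ce^{1/2+3a/2}.
\]
By the implicit function theorem and the Schauder estimates we can solve
\[
\mathcal{Q}(f_i+v)-\mathcal{Q}(f_i)=J(\vartheta\bar u)-\vartheta J\bar u\quad\text{in }D_4,\qquad v=0\quad\text{on }\partial D_4,
\]
with $\|v\|_{C^{6,1/2}}\leq C\ell^{-N}e^{1/2}$. Put $f_i'=f_i+v$.The right hand side of the equation vanishes in the interior of $U_{3/4}$, so the graph of $f_i'$ is minimal there. Also $J(v-\vartheta\bar u)=-\vartheta J\bar u+O(\ell^{-N}e)$, and therefore $\|v-\vartheta\bar u\|_{H^1}\leq Ce^{1/2+3a/2}$. Since $\|u_i-\bar u\|_{L^2}\leq C\ell e^{1/2}$, we conclude that
\begin{equation}\label{e:uv}
\|u_i-v\|_{L^2(U_{3/4})}\leq Ce^{1/2+3a/2},\qquad\|\nabla v\|_{L^2(U_{3/4})}\leq Ce^{1/2}.
\end{equation}

The first bound in (\ref{e:change}) holds for small $a$. In particular, the two adapted charts differ by much less than $\tau$. On $G_i$, the new height and the new tilt are bounded by $C|u_i-v|$ and $C|\nabla u_i-\nabla v|$. The rest of $V$ has mass at most $Ce$ and height at most $C(r_0+e^{1/4})$. So (\ref{e:uv}) gives (\ref{e:new}).

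Finally, on $D_{3/5}$ the function $v$ is the difference of two solutions, so it solves a homogeneous linear elliptic equation. Interior estimates, (\ref{e:uv}) and (\ref{e:L2}) give the second bound in (\ref{e:change}).
\end{proof}

\section{The Harnack inequality for necks}\label{s:harnack}

Until Section \ref{ss:conclusion}, $(V,g,f)$ is an $(\eps,\rho,e)$-configuration which has already been corrected, in the sense that
\begin{equation}\label{e:corrected}
\fh(Z_\rho)\leq e^{1+2a}.
\end{equation}
We work in the adapted chart. By (\ref{e:L2}) we have $\|u\|\leq Ce^{1/2+a}$. We fix $0<\sigma\leq1/8$, and we call a quantity \emph{negligible} if it is bounded by $C_\sigma e^{1+2\alpha}$. By the choice of exponents in (\ref{e:scales}), quantities bounded by
\[
C_\sigma(s\tau)^{-N}e^{1+a}\qquad\text{or}\qquad C_\sigma\,s\,\tau^{-N}e
\]
are negligible.

Let $\chi=\chi(x)$ be a cutoff function that equals $1$ for $|x|\leq s$ and vanishes for $|x|\geq2s$, with $|D^k\chi|\leq Cs^{-k}$ for $k\leq3$. We call a function or vector field of $y$ \emph{tame} if it is supported in $\{|y|<\rho-\tau/2\}$ and its $C^4$-norm is at most $C_\sigma\tau^{-6}$. For the functions $h$ that we build below from $\chi$ and tame data, the last term in (\ref{e:taylor}) is negligible.

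\subsection{The tilt along the axis controls the excess}

We first observe that almost none of the excess lies away from the axis:
\begin{equation}\label{e:away}
\fa\big(Z_{\rho-\tau/2}\cap\{|x|\geq s\}\big)\leq Cs^{-2}e^{1+a}.
\end{equation}
Indeed, by (\ref{e:height}) the support of $\mu$ in $\{|x|\geq s/4\}$ splits into a part near $P_1$ and a part near $P_2$, at distance at least $cs$ from each other. Let $\delta$ be the signed $g$-distance from $P_i$. Since $P_i$ is minimal, the trace of the Hessian of $\delta$ over the tangent plane of $V$ is $O(|\delta|+|\nabla^V\delta|)$. Testing stationarity with $\zeta^2\delta\nabla\delta$, for a cutoff function $\zeta$, gives
\[
\int\zeta^2|\nabla^V\delta|^2\,d\mu\leq C\int(\zeta^2+|\nabla\zeta|^2)\,\delta^2\,d\mu .
\]
As $\tilt\leq C(|\nabla^V\delta|+|\delta|)$, we get $\fm(Z_{\rho-\tau/4}\cap\{|x|\geq s/2\})\leq Cs^{-2}\fh(Z_\rho)$. Now (\ref{e:away}) follows from Proposition \ref{p:lip}.

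Consequently, when we apply (\ref{e:taylor}), the region where $\chi$ is not constant contributes only a negligible amount.

\begin{lemma}\label{l:cacc}
For every tame function $w=w(y)\geq0$,
\[
\int\chi w\,d\fa\leq C\int\chi w\,d\ft+\text{\rm negligible}.
\]
\end{lemma}

\begin{proof}
The field $W=\chi w\,(x,0)$ is tangent to both planes. Where $\chi=1$, the Euclidean part of $I_W$ is
\begin{equation}\label{e:virial}
w\,(1+|\nu_y|^2)-\langle x,\nu_x\rangle\langle\nu_y,\nabla w\rangle .
\end{equation}
So if we put $h=\chi w(1+|\nu_y|^2)$, then $|I_W-h|_*\leq C\eps w+Cs|\nabla w|$ for $|x|\leq s$. By Lemma \ref{l:taylor},
\[
\cE(h)=\cE(h-I_W)\leq C\eps\int\chi w\,d\fa+\text{negligible}.
\]
On the other hand, on $G_i$ we have $(1+|\nu_y|^2)\sqrt{1+|\nabla u_i|^2}\geq1+|\nabla u_i|^2/3$. Therefore
\[
\cE(h)\geq c\int\chi w\,d(\fa-\fb)-2\int\chi w\,d\fb-\text{negligible}.
\]
For small $\eps$ it follows that $\int\chi w\,d\fa\leq C\int\chi w\,d\fb+\text{negligible}$. Now apply (\ref{e:bad}) with $\eta=1/2C$, and use $\fm\leq\fa$ to absorb the term containing $\fm$.
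\end{proof}

\subsection{The stress of the necks}

\begin{proposition}[Harnack inequality]\label{p:harnack}
For $0<\sigma\leq1/8$,
\begin{equation}\label{e:harnack}
\fm(Z_{\rho-\tau})\leq\fa(Z_{\rho-\tau})\leq C\sigma^{-n-1/2}\,\ft(Z_\sigma)+C_\sigma e^{1+2\alpha}.
\end{equation}
The constant $C$ and the required smallness of $\eps$ do not depend on $\sigma$.
\end{proposition}

\begin{proof}
We may assume $2s<\sigma$, since otherwise the claim follows from (\ref{e:L2}) by enlarging $C_\sigma$. Let $Y=Y(y)$ be a tame vector field on $\R^{n-1}$, and put
\[
W=\chi\,\big(-(\dv Y)\,x,\ Y\big),\qquad S_Y(y,\nu)=(\dv Y)\,|\nu_y|^2+\langle\nu_y,DY\,\nu_y\rangle .
\]
The field $W$ is tangent to both planes. Where $\chi=1$, the Euclidean part of $I_W$ is
\[
-S_Y+\langle x,\nu_x\rangle\langle\nu_y,\nabla\dv Y\rangle .
\]
Hence $|I_W+\chi S_Y|_*\leq C\eps(|Y|+|DY|)+Cs|D^2Y|$ for $|x|\leq s$.

Since $S_Y$ is quadratic in $\nu_y$, we have $\int\chi S_Y\,d\bC=\cL(\chi S_Y)=0$. Thus $\int\chi S_Y\,dV=\cE(I_W+\chi S_Y)$, and Lemma \ref{l:taylor} gives
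\begin{equation}\label{e:stress}
\Big|\int\chi S_Y\,dV\Big|\leq C\eps\int\chi\,(|Y|+|DY|)\,d\fa+\text{negligible}.
\end{equation}
This is the precise form of (\ref{e:heur}).

Put $k=n+1/2$. We take $Y=\psi(|y|)\,y$ with $\psi=\psi_0\vartheta$, where both factors are smooth and nonincreasing. The function $\psi_0$ is constant near $0$, equals $t^{-k}$ for $t\geq\sigma$, and satisfies $\psi_0+t|\psi_0'|\leq C\sigma^{-k}$. The function $\vartheta$ is a cutoff that equals $1$ on $[0,\rho-\tau]$ and vanishes on $[\rho-2\tau/3,\infty)$. Let $w=\psi-|y|\psi'$. Then $Y$ and $w$ are tame, and $|Y|+|DY|\leq Cw$. Since $\psi'\leq0$,
\[
S_Y\leq\big(n\psi+|y|\psi'\big)\,|\nu_y|^2 .
\]
For $|y|\geq\sigma$, put $E=-|y|\psi_0\vartheta'\geq0$. Then
\[
n\psi+|y|\psi'=-\tfrac12\psi-E,\qquad w=(k+1)\psi+E ,
\]
so $S_Y\leq-cw|\nu_y|^2$ there. For $|y|<\sigma$, both $w$ and $n\psi$ are at most $C\sigma^{-k}$. Hence (\ref{e:stress}) yields
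\[
\int\chi w\,d\ft\leq C\sigma^{-k}\,\ft(Z_\sigma)+C\eps\int\chi w\,d\fa+\text{negligible}.
\]
By Lemma \ref{l:cacc} we may replace $\ft$ by $\fa$ on the left, and then absorb the second term on the right. Since $w\geq1$ for $|y|\leq\rho-\tau$, the proposition follows from (\ref{e:away}).
\end{proof}

\subsection{Necks lower the density}

\begin{proposition}\label{p:density}
If $\Theta(V,0)\geq2$, then
\[
\fm(Z_{\rho-\tau})+|f(0)|^2\leq C\big(K(f)^2+[g]+e^{1+2\alpha}\big).
\]
\end{proposition}

\begin{proof}
We take $\sigma=1/10$ and write $K=K(f)$. Let $\varphi=\varphi(|p|)$ be a smooth nonincreasing function in the original coordinates, equal to $1$ on $B_{1/8}$ and supported in $B_{1/4}$. Let $c_\varphi$ be its integral over a hyperplane through the origin. By (\ref{e:mono}),
\begin{equation}\label{e:lower}
\int\varphi\,d\mu\geq2c_\varphi-C[g].
\end{equation}

Write $R_i$ as a graph over the hyperplane through the origin parallel to its tangent plane at the point above $0$. In $B_{1/4}$ this graph has slope at most $CK$ and height at least $c|f_i(0)|-CK$. Since $\varphi$ is nonincreasing, and $\varphi'\leq-c$ on some interval,
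\begin{equation}\label{e:refmass}
\int_{R_1}\varphi+\int_{R_2}\varphi\leq2c_\varphi-c|f(0)|^2+CK^2 .
\end{equation}

In the adapted chart, the left hand side of (\ref{e:lower}) is $\int h_0\,dV$, where $h_0$ is the product of $\varphi\circ\Psi_f^{-1}$ and a tangential Jacobian $1+O(\eps)$. The integral $\int h_0\,d\bC$ is the left hand side of (\ref{e:refmass}). The number $\cL(h_0)$ is the first variation of this weighted area at $R_1\cup R_2$, under a displacement bounded by $C|u_i|$. On $R_i\cap B_{1/4}$, the normal derivative of $\varphi$ and the Euclidean mean curvature are at most $C(|f(0)|+K)$. So
\[
|\cL(h_0)|\leq C\big(|f(0)|+K\big)\|u\| .
\]

Now let $w(y)=\varphi(\Psi_f^{-1}(0,y))$ and $W=\chi w\,(x,0)$, and put $h=h_0-I_W+\chi w|\nu_y|^2$. By (\ref{e:virial}) we have $|h|_*\leq C(\eps+s)$ for $|x|\leq s$. Lemma \ref{l:taylor} gives
\begin{align*}
\int h_0\,dV+\int\chi w\,d\ft&=\int h_0\,d\bC+\cL(h_0)+\cE(h)\\
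&\leq\int h_0\,d\bC+\cL(h_0)+C\eps\,\fa(Z_{1/2})+\text{negligible}.
\end{align*}
We have $w=1$ for $|y|\leq1/10$, and $\|u\|^2$ is negligible. Combining the above estimates with (\ref{e:away}) and Young's inequality, we obtain
\[
\ft(Z_{1/10})+c|f(0)|^2\leq C\big(K^2+[g]+e^{1+2\alpha}\big)+C\eps\,\fa(Z_{1/2}).
\]
By Proposition \ref{p:harnack} we may replace $\ft(Z_{1/10})$ by $c\,\fa(Z_{\rho-\tau})$, and then absorb the last term.
\end{proof}

\subsection{Conclusion of the argument}\label{ss:conclusion}

\begin{theorem}\label{t:local}
There is an $\eps_*>0$ with the following property. Let $g$ be a smooth metric on $B_8$ with $g(0)=g_0$. Let $V$ be an admissible $g$-stationary integral varifold in $B_8$ whose mass ratios are at most $4$. Suppose that
\[
[g]+\bF_{B_8}(\mu,\bC)\leq\eps_*\qquad\text{and}\qquad\Theta(V,0)\geq2 .
\]
Then $V=|R_1|+|R_2|$ in $B_{1/2}$ for some reference pair $f$, and $\|f\|\to0$ as $\eps_*\to0$.
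\end{theorem}

\begin{proof}
We first summarize what has been proved. Suppose we are given an $(\eps,\rho,e)$-configuration with $\rho\geq7/8$, $\eps$ small and $\Theta(V,0)\geq2$. Apply Proposition \ref{p:correct}. Then apply Propositions \ref{p:harnack} and \ref{p:density} to the result, with $Ce$ in place of $e$. We obtain a pair $f'$ satisfying (\ref{e:change}) and a radius $\rho'=\rho-Ce^\alpha$, such that the graphs of $f'$ are minimal in the corresponding cylinder and, with $m=\fm_{f'}(Z_{\rho'})$,
\begin{align}
\fh_{f'}(Z_{\rho'})&\leq e^{1+2\alpha},\label{e:s1}\\
\fm_{f'}(Z_\sigma)&\geq c\,\sigma^{n+1/2}m-C_\sigma e^{1+2\alpha}\qquad(0<\sigma\leq1/8),\label{e:s2}\\
m+|f'(0)|^2&\leq C\big(K(f')^2+[g]+e^{1+2\alpha}\big).\label{e:s3}
\end{align}
We call such a correction \emph{collapsing} if $m\leq\frac12e^{1+\alpha}$.

Below, $\sigma$ is a small constant to be fixed at the end. We write $o(1)$ for quantities that tend to zero as $\eps_*\to0$ with $\sigma$ fixed, uniformly in all indices.

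\medskip\noindent\emph{Step 1: collapsing corrections.} Solve the minimal surface equation on $D_4\subset P_i$ with zero boundary values. This gives a reference pair with $\|f\|\leq C[g]$. By Allard's compactness theorem we obtain a configuration with $\rho=1$ and $e=o(1)$.

If its correction is collapsing, then by (\ref{e:s1}) the result is a configuration with parameters $\rho'$ and $e^{1+\alpha}$, and we correct again. Along this process the parameters $e$ decrease superexponentially. So the total loss of radius, $\sum Ce^\alpha$, and the total change of the pair, $\sum e^{1/4}$, are $o(1)$.

Suppose that all corrections are collapsing. Then the pairs converge to a pair $f$ whose graphs are minimal in $\Psi_f^{-1}(Z_{3/4})$, and $\fh_f(Z_{3/4})=0$. So $V$ is supported in $R_1\cup R_2$ there. By the constancy theorem and the closeness to $\bC$, each of the four half-sheets has multiplicity one. This is the assertion of the theorem.

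It remains to derive a contradiction if some correction is not collapsing. We denote its input parameter by $e_0$, its output by $(V_0,g_0',f^0)$, and its value of $m$ by $m_0$. Thus $m_0>\frac12e_0^{1+\alpha}>0$.

\medskip\noindent\emph{Step 2: passing to smaller scales.} We construct corrected configurations $(V_k,g_k',f^k)$, with input parameters $e_k$ and values $m_k$. Put $Q_k=K(f^k)^2+[g_k']$. We claim that
\begin{equation}\label{e:induct}
m_k>\tfrac12e_k^{1+\alpha},\qquad m_k\geq(c_*\sigma^{1/2})^k\,m_0,\qquad Q_k\leq(2\sigma)^kQ_0 ,
\end{equation}
where $c_*>0$ does not depend on $\sigma$. Note that $Q_0=o(1)$. The first inequality implies $e_k^{1+2\alpha}=o(1)\,m_k$, so that (\ref{e:s3}) becomes
\begin{equation}\label{e:upper}
m_k+|f^k(0)|^2\leq CQ_k .
\end{equation}

Given stage $k$, dilate by $\sigma^{-1}$ about the origin. This gives $V_{k+1}$, $g_{k+1}'$ and the pair $\tilde f(z)=\sigma^{-1}f^k(\sigma z)$, with
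\[
[g_{k+1}']\leq\sigma[g_k'],\qquad K(\tilde f)\leq\sigma K(f^k),\qquad\|\tilde f\|\leq C_\sigma Q_k^{1/2}+C|\nabla f^k(0)| .
\]
The adapted chart of $\tilde f$ is the dilation of that of $f^k$. So
\[
\fm_{\tilde f}(Z_1)\leq\sigma^{-n}m_k,\qquad\fh_{\tilde f}(Z_1)\leq\sigma^{-n-2}e_k^{1+2\alpha}=o(1)\,m_k .
\]
We check below that $|\nabla f^k(0)|=o(1)$, so that $\|\tilde f\|=o(1)$. Proposition \ref{p:lip}, applied to $f^k$, then shows that $\bF_{B_1}(V_{k+1},\bC)=o(1)$. Thus we have a configuration with $\rho=1$ and $e_{k+1}=2\sigma^{-n}m_k$. Let $f^{k+1}$ be its correction. By (\ref{e:change}),
\begin{equation}\label{e:drift}
\|f^{k+1}-\tilde f\|_{C^{6,1/2}(D_{1/2})}^2\leq o(1)\,m_k .
\end{equation}

By (\ref{e:drift}) and (\ref{e:upper}), the slope $\nabla f^k(0)$ changes by at most $o(1)Q_k^{1/2}$ in each step. These changes are summable by (\ref{e:induct}), so the slope remains $o(1)$. The same two estimates give
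\[
Q_{k+1}\leq2\sigma^2K(f^k)^2+\sigma[g_k']+o(1)\,Q_k\leq2\sigma Q_k .
\]

For the lower bound, (\ref{e:s2}) at radius $\sigma/8$ gives $\fm_{\tilde f}(Z_{1/8})\geq c\sigma^{1/2}m_k-o(1)\,m_k$. On $Z_{1/8}$, the tilt in the chart of $\tilde f$ is at most a constant times the sum of the tilt in the chart of $f^{k+1}$ and the $C^1(D_{1/2})$-norm of $f^{k+1}-\tilde f$. So (\ref{e:drift}) gives $\fm_{\tilde f}(Z_{1/8})\leq Cm_{k+1}+o(1)\,m_k$. Hence
\[
m_{k+1}\geq c_*\sigma^{1/2}m_k .
\]
Since $e_{k+1}=2\sigma^{-n}m_k=o(1)$, this also implies $m_{k+1}>\frac12e_{k+1}^{1+\alpha}$. The induction is complete.

\medskip\noindent\emph{Step 3: the contradiction.} By (\ref{e:induct}) and (\ref{e:upper}),
\[
(c_*\sigma^{1/2})^k\,m_0\leq m_k\leq C(2\sigma)^kQ_0\qquad\text{for all }k .
\]
Fix $\sigma$ with $2\sigma<c_*\sigma^{1/2}$, and then take $\eps_*$ small. Letting $k\to\infty$ gives $m_0=0$, a contradiction.
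\end{proof}

\section{Regularity of stationary varifolds and tangent flows}

\begin{proof}[Proof of Theorem \ref{t:dichotomy}]
Let $q\in B_{3/2}$ be any point with $\Theta(V,q)\geq2$. By Allard's theorem, $q$ is as close to the axis as we like if $\eps$ is small. Translate $q$ to the origin, normalize the metric there by a linear map close to the identity, and dilate by $100$. The mass ratios are at most $4$ by monotonicity, so Theorem \ref{t:local} applies. Thus in $B_{1/300}(q)$ the varifold is the sum of two smooth minimal graphs, which are $C^1$-close to $P_1$ and $P_2$.

These graphs meet along a graph over the axis, and every point of their intersection has density $2$. So we can repeat the argument at those points. If the second alternative fails, then in a bounded number of steps we cover a fixed neighborhood of the axis in $\overline{B}_1$. Outside this neighborhood Allard's theorem applies. The local sheets are distinguished by their tangent planes, and so they fit together to form two graphs.
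\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cone}]
We have $\Theta(V,p)=2$. In normal coordinates at $p$, a suitable dilation of $V$ satisfies the hypotheses of Theorem \ref{t:dichotomy}, and the second alternative fails at the origin.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:three}]
By the stratification theorem \cite{White_strat}, outside a set of dimension at most $n-3$, which is empty for $n=2$, every point $p\in\spt V$ has a tangent cone of the form $\bC_0\times\R^{n-2}$. The link of $\bC_0$ is a stationary integral $1$-varifold in $S^2$. It is a cycle mod $2$, and its length is $2\pi\Theta(V,p)<6\pi$.

Each vertex of the link has density less than $3$. So the number of its edges, counted with multiplicity, is even and less than $6$. As in Lemma \ref{l:network}, the edges therefore continue straight through every vertex. Hence the link is a sum of great circles, and there are at most two of them. The tangent cone is thus a hyperplane, a crossing, or a hyperplane of multiplicity two. In the first case $p\notin\cS(V)$ by Allard's theorem. In the second case $p\notin\cS(V)$ by Theorem \ref{t:cone}. In the third case $p\in\cF(V)$.
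\end{proof}

\begin{proof}[Proof of Corollary \ref{c:flow}]
The tangent flow is selfsimilar at negative times. So $N$ is an integral varifold that is stationary for the metric $e^{-|p|^2/2n}g_0$. It is a cycle mod $2$, because limits of cyclic flows are cyclic \cite{White_chains}. By Huisken's monotonicity formula \cite{Huisken}, the density of $N$ at any point is at most the Gaussian density of $\cM$ at $X$, and hence is less than $3$. Now apply Corollary \ref{c:three}, and note that $\cS(N)$ is closed.
\end{proof}

\end{document}
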